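\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbf{E}}
\begin{document}
\title{Anosov Diffeomorphisms and Expanding Maps on Every Exotic Torus of Dimension at Least Six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In \cite{Sm}, Smale asked which closed manifolds carry Anosov diffeomorphisms, and Shub \cite{Sh} took up the same problem for expanding maps. Franks \cite{F} and Newhouse \cite{N} showed that a manifold with a codimension one Anosov diffeomorphism is homeomorphic to a torus. Gromov \cite{G} completed the proof that a manifold with an expanding map is homeomorphic to an infranilmanifold. These theorems do not say which smooth structures occur.

In 1978 Farrell and Jones \cite{FJ1}, \cite{FJ2} found that exotic ones do occur: they constructed both kinds of maps on the connected sum of a torus with an exotic sphere. Farrell and Gogolev later obtained Anosov diffeomorphisms of higher codimension on connected sums of this type \cite{FG1}, and expanding maps on certain tori with exotic $PL$ structures \cite{FG2}. The smoothings of a torus form a direct sum with one summand for each coordinate subtorus, and connected sums account for only one summand. To our knowledge it has remained open whether every exotic torus carries such maps, and whether any torus with an exotic $PL$ structure carries an Anosov diffeomorphism.

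Here we answer both questions in all dimensions $n\geq 6$. The method uses finite covers, as in Farrell and Ontaneda's note on the Ricci flow \cite{FO}. They pass to a finite cover with enough room to join two inequivalent structures by a path of pinched metrics, and they use stability to show that a certain class is locally constant. A torus covers itself, so room can be gained without changing the topological manifold. In a large cover we join an exotic structure to its pull-back by a linear map, along a path that is stationary outside a very thin set. A local constancy argument provides the homotopy from which this path is built.

{\it Definition.} A smooth self-map $f$ of a closed connected manifold is {\it expanding} if, for some Riemannian metric, $Df$ lengthens every nonzero vector. A diffeomorphism is {\it Anosov} if the tangent bundle is the sum of two continuous invariant subbundles, one expanded and the other contracted. It has {\it codimension one} if one of them is a line bundle.

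{\bf Theorem.} {\it Let $\Sigma$ be a closed smooth manifold homotopy equivalent to the $n$-torus.

(i) If $n\geq 5$, then $\Sigma$ admits an expanding map.

(ii) If $n\geq 6$, then $\Sigma$ admits a codimension one Anosov diffeomorphism.}

{\bf Proof.} Write $T^m=\R^m/\Z^m$ and $T=T^n$. We quote four results from the topology of manifolds.

(1) A closed manifold homotopy equivalent to $T^n$, $n\geq 5$, is homeomorphic to it (\cite{HW}, \cite{KS}).

(2) If $P$ is a smooth manifold of dimension at least 5, the isotopy classes of smooth structures $P_\alpha$ on $P$ correspond to the elements $\alpha\in[P,Top/O]$, compatibly with covers. A closed two-sided smooth hypersurface $P'\subset P$ of dimension at least 5 is isotopic to a smooth submanifold of $P_\alpha$ diffeomorphic to $P'_{\alpha|P'}$ (\cite{KS}, Essays I and IV).

(3) $Top/O$ is a 2-connected infinite loop space with finite homotopy groups. For $m\geq5$ the map $Top(m)/O(m)\to Top/O$ is $(m+2)$-connected (\cite{KS}, Essay V, \S5).

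(4) Let $m\geq5$, let $B$ be a compact smooth manifold and let $B_0\subset B$ be a subcomplex. A {\it sliced smoothing} of $B\times T^m$ is a smooth structure, standard near $B_0\times T^m$, for which the projection $pr$ to $B$ is a smooth bundle. Two of them are {\it concordant} if they are the ends of a sliced smoothing over $(B,B_0)\times[0,1]$. The vertical tangent bundle is a vector bundle structure on the vertical tangent microbundle, which is trivialized by translations. It therefore gives a classifying map
$$(B,B_0)\times T^m\longrightarrow (Top(m)/O(m),*).$$
This is a bijection from concordance classes to homotopy classes, and composing with the map to $Top/O$ gives the class of the total space in (2) (Morlet; see \cite{BL} and \cite{KS}, Essay V).

We shall use the following consequence of (4). Suppose that the classifying map of a sliced smoothing has the form $c\circ pr$. Pull the smoothing back by
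$$(b,y)\mapsto(b,Gy+\tau(b)), \eqno(*)$$
where $G$ is an integer matrix with $\det G>0$ and $\tau:B\to T^m$ is smooth. The result is concordant to the original smoothing. Indeed, $(*)$ commutes with $pr$, and it changes the trivialization only by the constant element $G$ of the connected group $GL_m^+(\R)$.

By (1) and (2), $\Sigma=T_\kappa$ for some $\kappa\in[T,Top/O]$. We treat the two parts of the theorem together. For each we choose an integer matrix $A$ with $A^*\kappa=\kappa$ and a linear surjection $z:\R^n\to\R^s$.

For {\it (i)}, let $s=0$ and $A=kI$, where $k>1$ is congruent to 1 modulo the orders of the groups $\pi_j(Top/O)$, $j\leq n$. The stable splitting of $T$ gives $[T,Top/O]=\bigoplus_{J}\pi_{|J|}(Top/O)$, summed over $J\subset\{1,\dots,n\}$. Since $A^*$ multiplies the summand $J$ by $k^{|J|}$, it fixes $\kappa$.

For {\it (ii)}, let $s=1$. Take a matrix in $GL_n(\Z)$ with one simple eigenvalue inside the unit circle and all others outside. The inverse of the companion matrix of $r^n-r^{n-1}-\dots-r-1$ will do \cite{B}. Since $[T,Top/O]$ is finite, some positive even power $A$ of this matrix fixes $\kappa$. Choose $z\neq0$ with $zA=\lambda z$, $0<\lambda<1$. Then $z$ is injective on $\Z^n$, because $A^{-j}v\to0$ for $v\in\ker z$. We fix its sign so that $z(e_n)>0$, where $e_1,\dots,e_n$ is the standard basis.

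In both cases $\ker z$ has a norm $|\cdot|_A$ with $|Av|_A\geq\mu|v|_A$ for some $\mu>1$, and $m=n-s$ is at least 5. Let $\Gamma\subset T$ be the union of the $n$ coordinate circles. By (3), $\kappa$ lifts to a map $c:T\to Top(m)/O(m)$ that is constant near $\Gamma$, and $c\circ A$ is homotopic to $c$ relative to $0$.

A {\it family} $\cE=(E,\pi,X)$ over $B$ consists of a smooth bundle $\pi:E\to B$ with closed $n$-dimensional fibers and a smooth map $X:E\to T$. It is {\it standard} over $b$ if $X$ is a diffeomorphism on the fiber over $b$. Given a linear map $y:\R^n\to\R^s$, it is {\it $y$-regular} if $X^*dy$ has rank $s$ on the tangent spaces of the fibers. (For $s=0$ this is no condition.) Two families over $T$ are {\it $y$-concordant} if they are isomorphic to the ends of a $y$-regular family over $T\times[0,1]$ that is standard over $0\times[0,1]$. This relation is symmetric and transitive.

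For a family $\cE$ over $T$, let $A^*\cE$ be the family with total space
$$\{(p,x,\xi)\in T\times T\times E\,:\,\pi(\xi)=Ap,\ X(\xi)=Ax\}$$
and with the two maps $p$ and $x$. This space is a finite cover of $E$. If $\cE$ is standard over $\Gamma$, then $A^*\cE$ is standard over $A^{-1}\Gamma$.

{\bf Claim 1.} {\it There is a family $\cE$ over $T$ that is standard over $\Gamma$ and $z$-concordant to $A^*\cE$. Its total space is $T\times T$ with the smoothing $\kappa\circ pr$, and $(\pi,X)$ is homotopic to the identity.}

Let $E'$ be a sliced smoothing of $T\times T^m$, standard near $\Gamma\times T^m$, with classifying map $c\circ pr$. Its projection to $T^m$ is only continuous. Replace it by a smooth map $Y$, homotopic to it relative to $\Gamma\times T^m$. We do the same for each concordance below, relative to the prescribed standard part and keeping the maps already chosen at the ends.

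If $s=0$, take $\cE=(E',pr,Y)$. The sliced smoothing underlying $A^*\cE$ is obtained from $E'$ by the base change $A$ and a map of the form $(*)$. Since $c\circ A\simeq c$, the claim follows from (4).

If $s=1$, take $E=E'\times T^1$ and $X=(Y,w)$, where $w$ is the coordinate on $T^1$. For $g\in SL_n(\Z)$ write $g\cE=(E,\pi,gX)$. Applying $g$ to a $zg$-concordance gives a $z$-concordance. We need two kinds of concordances.

(a) {\it If $ge_n=e_n$, then $\cE$ and $g\cE$ are $y$-concordant whenever $y(e_n)\neq0$.} We have $gX=(GY,w+\ell Y)$, with $G\in SL_m(\Z)$ and $\ell$ an integer row vector. After taking $w+\ell Y$ as a new circle coordinate, this map becomes $(GY,w)$. By $(*)$, the sliced smoothings $(E',Y)$ and $(E',GY)$ are concordant. The product of such a concordance with $T^1$ is $y$-regular, because $X^*dy(\partial_w)=y(e_n)$.

(b) {\it Let $\sigma(x)=x+x_ne_1$. There is an $\epsilon\in(0,1)$ such that $\cE$ and $\sigma\cE$ are $y$-concordant whenever $|y(e_i)|<\epsilon\, y(e_n)$ for all $i<n$.} This time regard $E$ as a sliced smoothing over $B=T\times T^1$, with $B_0=0\times T^1$. Then $\sigma$ is a fiberwise translation, so $(*)$ gives a concordance over $B\times[0,1]$. As a family over $T\times[0,1]$ it is $x_n$-regular, because $X^*dx_n=dw$. By compactness it is $y$-regular for all $y$ near $x_n$, and for all positive multiples of such $y$.

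Let $\mathcal V$ be the set of primitive vectors $v\in\Z^n$ with $z(v)>0$. For $v\in\mathcal V$, let $[v]$ be the $z$-concordance class of $g\cE$, where $g\in SL_n(\Z)$ and $ge_n=v$. By (a) it does not depend on $g$. We show that it does not depend on $v$ either.

Suppose first that $v,v'\in\mathcal V$ are two members of a basis of $\Z^n$ and that $|z(v')-z(v)|<\epsilon z(v)$. Choose $g\in SL_n(\Z)$ with first column $v'-v$ and last column $v$. The group $z(\Z v+\Z v')$ is dense in $\R$. Hence, by adding combinations of $v$ and $v'$ to the other columns, we can arrange that $y=zg$ satisfies the condition in (b). Since $g\sigma e_n=v'$, we get $[v]=[v']$.

Suppose next only that $z(v)\leq z(v')<(1+\epsilon/2)z(v)$. Let $\Pi$ be a rank two direct summand of $\Z^n$ containing $v$ and $v'$, and let $v_0$ be primitive modulo $\Pi$. Every $v''\in v_0+\Pi$ forms part of a basis with $v$, and also with $v'$. As $z(v_0+\Pi)$ is dense, we can take $|z(v'')-z(v)|<\epsilon z(v)/2$. Then $[v]=[v'']=[v']$. The same coset shows that $z(\mathcal V)$ is dense in $(0,\infty)$, so any two elements of $\mathcal V$ are joined by a finite chain of such steps. Thus $[v]$ is constant.

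In particular $[e_n]=[A^{-1}e_n]$, so $\cE$ is $z$-concordant to $(E,\pi,A^{-1}X)$. Finally, $A^*\cE=(E,A^{-1}\pi,A^{-1}X)$. By (4), the homotopy $c\circ A\simeq c$ gives a concordance between $E'$ and its base change by $A$. Its product with $T^1$ is a $zA^{-1}$-concordance from $(E,\pi,X)$ to $(E,A^{-1}\pi,X)$, as in (a). Applying $A^{-1}$ to it completes the proof of Claim 1.

We now pass to large covers. Extend the concordance of Claim 1 to a $z$-regular family $(\bE,(\pi,t),X)$ over $T\times[0,2]$, equal to $\cE$ for $t=0$ and to $A^*\cE$ for $1\leq t\leq2$. It is standard over the compact set
$$Z=(0\times[0,1])\cup(A^{-1}\Gamma\times[1,2]).$$
Fix a Riemannian metric on $\bE$. Let $T_N=\R^n/N\Z^n$, and let $\bE_N\to\bE$ be the pull-back of the cover $T_N\to T$ by $X$, with the lifted metric. Write $x:\bE_N\to T_N$ for the lift of $X$, and let $\omega=x^*dz$. This form is closed.

Fix an irrational $\theta\in(0,1)$ and a smooth function $\beta:\R\to[0,1]$ equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. For $N>L\geq1$ define $\psi:\R\to\R$ by
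$$\psi(r)=\beta\big((r-N\theta)/L\big)\ \mbox{ for }N\theta\leq r\leq N\theta+N,\qquad \psi(r+N)=\psi(r)+1 .$$
For $x\in\R^n$ and $0\leq t\leq2$ put
$$Q(x)=(\psi(x_1),\dots,\psi(x_n)),\qquad \delta(x)=Q(Ax)-AQ(x),$$
$$Q_t(x)=Q(x)+A^{-1}\sum_{i=1}^n\beta\big(n(t-1)-i+1\big)\,\delta_i(x)\,e_i .$$
The map $\delta$ is $N\Z^n$-periodic. It is bounded independently of $N$ and $L$, since $|\psi(r)-r/N|\leq2$. Hence $Q_t$ induces a map $q_t:T_N\to T$ homotopic to $x\mapsto x/N$. We have $q_t=q_0$ for $t\leq1$, and
$$Aq_2(x)=q_0(Ax). \eqno(5)$$
There is a constant $C_0$, independent of $N$ and $L$, that bounds $L|\partial_xq_t|$, $|\partial_tq_t|$ and all second derivatives of $q_t(x)$.

Let $K\subset T$ be the set of points $p$ such that some coordinate of $p$ or of $Ap$ equals $\theta$ modulo 1, and let $K_N=\{x\in T_N:x/N\in K\}$. There is an $R$, depending only on $L$ and $A$, such that $Q$ and $\delta$ are locally constant and integral outside the $R$-neighborhood of $K_N$. There $AQ_t(x)$ has at most one coordinate that is not an integer. Consequently
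$$\mathrm{dist}(x,K_N)>R\quad\Longrightarrow\quad \partial_xq_t(x)=0\ \mbox{ and }\ (q_t(x),t)\in Z. \eqno(6)$$

Define $\Psi=\pi-q_t(x):\bE_N\to T$. By regularity, $(d\pi,dt,\omega)$ is surjective at every point of the compact manifold $\bE$. Also
$$d\Psi=d\pi-\partial_tq_t\,dt-\partial_xq_t\,dx .$$
So we can fix $L$ so large that $(d\Psi,dt,\omega)$ is surjective everywhere, with a right inverse bounded independently of $N$. This also fixes $R$. Then $W=\Psi^{-1}(0)$ is a compact manifold and $t:W\to[0,2]$ is a submersion. On each fiber $M_t$ the form $\omega$ has rank $s$. Put $M=M_0$, with the induced metric.

{\bf Claim 2.} {\it $M$ is diffeomorphic to $\Sigma$.}

The part $E_N$ of $\bE_N$ over $t=0$ is $T\times T_N$ with the smoothing $\kappa\circ pr$. Identify $T\times T_N$ with $T\times T$ by $(p,x)\mapsto(p-x/N,\,x/N)$. Then $\Psi:E_N\to T$ is a smooth bundle homotopic to the first projection, and the class of the smoothing restricts to $\kappa$ on $0\times T$.

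Let $T^0\subset T^1\subset\dots\subset T^n$ be coordinate subtori, and put $P_j=\Psi^{-1}(T^j)\subset E_N$. By the homotopy sequence of the bundle, $P_j$ is connected and aspherical, with fundamental group $\Z^j\times\Z^n$. On the other hand, repeated use of (2) gives smooth submanifolds $P'_0\subset\dots\subset P'_n=E_N$, where $P'_j$ is an isotopic copy of $T^j\times T$ and $P'_0$ is diffeomorphic to $T_\kappa$.

We have $P_n=P'_n$. Suppose that $P_{j+1}$ has been identified with $P'_{j+1}$ by a diffeomorphism inducing the identity on fundamental groups. The hypersurfaces $P_j$ and $P'_j$ lift to the infinite cyclic cover with group $\Z^j\times\Z^n$, and both lifts are homotopy equivalences. After moving one of them by a deck transformation, they are disjoint and bound an $h$-cobordism of dimension at least 6. Free abelian groups have trivial Whitehead group \cite{BHS}, so this cobordism is a product. It identifies $P_j$ with $P'_j$, again inducing the identity on fundamental groups. By induction $M=P_0$ is diffeomorphic to $P'_0$, as claimed.

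Call a point $\xi\in M$ {\it good} if $\mathrm{dist}(x(\xi),K_N)>R+2$.

{\bf Claim 3.} {\it There are a constant $C$, independent of $N$, and a smooth covering map $f:M\to M$ such that
$$|Df(u)|\geq|u|/C,\qquad \mathrm{dist}\big(x(f(\xi)),Ax(\xi)\big)\leq C$$
for all $u\in TM$ and $\xi\in M$, and $x\circ f=A\circ x$ at good points. If $s=1$, then $f$ is a diffeomorphism and $f^*\omega=\lambda\omega$.}

In this argument ``bounded'' means bounded independently of $N$. Let $V_1$ be the vector field of least norm on $\bE_N$ with $(d\Psi,dt,\omega)(V_1)=(0,1,0)$. By the choice of $L$ and the bounds on $q_t$, it is bounded together with its covariant derivative.

At points of $W$ with $\mathrm{dist}(x,K_N)>R$ we have $(\pi,t)\in Z$, by (6). So near such a point $(\pi,t,x)$ is a local diffeomorphism, and we can define $V_0$ by
$$d\pi(V_0)=\partial_tq_t,\qquad dt(V_0)=1,\qquad dx(V_0)=0 .$$
This field also satisfies $(d\Psi,dt,\omega)(V_0)=(0,1,0)$. At these points it is bounded together with its covariant derivative, because the part of $\bE$ over $Z$ is compact.

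Choose a smooth $\chi:T_N\to[0,1]$ with $|d\chi|\leq2$, equal to 1 on the $(R+1)$-neighborhood of $K_N$ and to 0 outside its $(R+2)$-neighborhood. The field $V=\chi(x)V_1+(1-\chi(x))V_0$ is tangent to $W$, and its flow gives a diffeomorphism $h:M_0\to M_2$. By Gronwall's inequality $Dh$ and $Dh^{-1}$ are bounded. The map $h$ changes $x$ by a bounded amount, and it leaves $x$ unchanged at good points. Since $\omega$ is closed and $\omega(V)=0$, we have $h^*\omega=\omega$.

Now use the definition of $A^*\cE$ and (5). They give
$$M_0=\{(x,\xi)\in T_N\times E\,:\,X(\xi)=x \bmod \Z^n,\ \pi(\xi)=q_0(x)\},$$
$$M_2=\{(x,\xi)\in T_N\times E\,:\,X(\xi)=Ax \bmod \Z^n,\ \pi(\xi)=q_0(Ax)\}.$$
Thus $\rho(x,\xi)=(Ax,\xi)$ is a covering map $M_2\to M_0$ of degree $\det A$. It is the restriction of a lift of the fixed cover from the total space of $A^*\cE$ to $E$, so $D\rho$ and its inverse are bounded. When $s=1$ we have $\det A=1$ and $\rho^*\omega=\lambda\omega$. The map $f=\rho\circ h$ has all the properties in Claim 3.

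{\bf Claim 4.} {\it Let $\eta>0$. If $N$ is large, then for every $\xi\in M$ at most $\eta N$ of the points $\xi,f(\xi),\dots,f^N(\xi)$ fail to be good.}

Suppose not, and take an offending orbit segment for each of an unbounded set of $N$. By Claim 3, the points $p_j=x(f^j(\xi))/N\in T$ satisfy $\mathrm{dist}(p_{j+1},Ap_j)\leq C/N$. More than $\eta N$ of them lie within $(R+2)/N$ of $K$. A weak limit $\nu$ of the uniform measures on these sequences is therefore an $A$-invariant probability measure with $\nu(K)\geq\eta$.

The set $K$ is a finite union of cosets of connected subtori. It contains no torsion point, because $\theta$ is irrational. Among the cosets $H=p+S$ of connected subtori with $H\subset K$ and $\nu(H)>0$, choose one of least dimension. By Poincar\'e recurrence, $\nu(H\cap A^{-j}H)>0$ for some $j>0$. This intersection is again a finite union of cosets in $K$, so minimality forces $A^jH\subset H$. Hence $A^jS\subset S$ and $(A^j-I)p\in S$. As 1 is not an eigenvalue of $A^j$, the endomorphism $A^j-I$ of $T/S$ has finite kernel. So $p$ has finite order modulo $S$. Since $S$ is divisible, $H$ contains a torsion point. This contradiction establishes Claim 4.

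It remains to check hyperbolicity. Let $F=\ker\omega\subset TM$, so that $F=TM$ when $s=0$. This subbundle is invariant under $Df$. By (6), near a good point $M$ coincides with a cover of a standard fiber of $\cE$. So $Dx$ maps $F$ isomorphically onto $\ker z$ there, with bounds independent of $N$. For $u\in F$, put $\|u\|=|Dx(u)|_A$ at good points and $\|u\|=|u|$ elsewhere. The norms $\|\cdot\|$ and $|\cdot|$ are comparable, uniformly in $N$.

By Claim 3 there is an $a\in(0,1)$, independent of $N$, with $\|Df(u)\|\geq a\|u\|$ for all $u\in F$. If $u$ is based at $\xi$, and both $\xi$ and $f(\xi)$ are good, then $\|Df(u)\|\geq\mu\|u\|$. Choose $\eta>0$ so small that $\gamma=a^{2\eta}\mu^{1-2\eta}>1$, and then take $N$ as in Claim 4. We obtain
$$\|Df^N(u)\|\geq\gamma^N\|u\|\qquad\mbox{for all }u\in F.$$
Iterating, and averaging the metric along orbits as usual, we get a Riemannian metric in which $Df$ expands $F$. For $s=0$ this is {\it (i)}, by Claim 2.

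For $s=1$, choose a vector field $U$ on $M$ with $\omega(U)=1$. Then $f_*U=\lambda U+U'$, where $U'$ is a section of $F$. The map $U''\mapsto f_*^{-1}(\lambda U''-U')$ is a contraction of the space of continuous sections of $F$. Its fixed point satisfies $f_*(U+U'')=\lambda(U+U'')$. So $U+U''$ spans an invariant line bundle, complementary to $F$ and contracted by $Df$. This gives {\it (ii)}, and the proof is complete.

\vspace{.3in}

Together with the Franks--Newhouse theorem, part {\it (ii)} settles the codimension one case of Smale's question, up to diffeomorphism, in high dimensions.

{\bf Corollary 1.} {\it A closed connected smooth manifold of dimension $n\geq6$ admits a codimension one Anosov diffeomorphism if and only if it is homotopy equivalent to the $n$-torus.}

{\bf Corollary 2.} {\it A closed connected smooth manifold of dimension $n\geq5$ with abelian fundamental group admits an expanding map if and only if it is homotopy equivalent to the $n$-torus.}

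{\bf Proof.} A manifold with an expanding map is covered by $\R^n$ \cite{Sh}. If its fundamental group is abelian, that group is therefore free abelian of rank $n$, and the manifold is a homotopy torus. The converse is part {\it (i)}.

{\bf Corollary 3.} {\it For every $n\geq6$ there is a closed smooth $n$-manifold that admits an Anosov diffeomorphism and is not $PL$-homeomorphic to any infranilmanifold.}

{\bf Proof.} There are smooth homotopy $n$-tori that are not $PL$-homeomorphic to $T^n$ (\cite{W}, Chapter 15A). Part {\it (ii)} applies to them, and the only infranilmanifold with fundamental group $\Z^n$ is $T^n$.

{\bf Remark.} We do not know whether {\it (ii)} holds for $n=5$. The proof would need (3) and (4) for $m=4$. We also make no claim about exotic infranilmanifolds other than tori.

{\bf Acknowledgments.} Several ideas besides the use of finite covers in \cite{FO} are borrowed. Altering a linear map on a set that orbits rarely visit goes back to Farrell and Jones \cite{FJ1}. Sets that carry no invariant mass, as in Claim 4, were studied by Shub and Weiss \cite{SW}. The use of an irrational linear form in Claim 1 is close in spirit to Sikorav's work \cite{Si}, and the vector field in Claim 3 is a version of Moser's trick.

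\end{document}
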